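\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\1}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\newcommand{\K}{\mathsf K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title[Sharpness of the reconstruction transition for the GFF]
{Sharpness of the KT transition in the statistical reconstruction of the Gaussian free field}
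\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be a discrete Gaussian free field on a square of $\frac1n\Z^2$ with Dirichlet boundary conditions. Garban and Sep\'ulveda showed that the macroscopic observables of $\phi$ can be recovered from $\phi\pmod{\frac{2\pi}T}$ when $T$ is small, and cannot when $T$ is large. We close the gap between these regimes. There is one critical value $T_c$ with the following properties.
\begin{itemize}
\item If $T<T_c$, the error of the optimal estimator has bounded variance and exponentially decaying correlations.
\item If $T\ge T_c$, no non-zero macroscopic observable can be recovered, and the mean square error at a bulk point is of order $\log n$.
\end{itemize}
In particular the error jumps at $T_c$. The same value is the threshold for free boundary conditions. The proof decomposes the difference of two samples of the conditional law into independently oriented paths. Reversing one path in a rectangle with free boundary shifts two boundary segments rigidly against each other, and a gluing lemma turns such shifts into fluctuations inside a Dirichlet square.
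\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $\Lambda_n=[-1,1]^2\cap\frac1n\Z^2$ and write $\ip{f,g}=\sum_xf(x)g(x)$. The Gaussian free field (GFF) $\phi_n$ on $\Lambda_n$ has density proportional to $\exp(-\frac12\sum_{x\sim y}(\phi(x)-\phi(y))^2)$. It vanishes either on $\partial\Lambda_n$ (Dirichlet boundary conditions) or at one root vertex (free boundary conditions). An observer sees $e^{iT\phi_n}$ and wishes to estimate the macroscopic observables $n^{-2}\ip{\phi_n,f}$. The best estimator in mean square is
\[
F_T:=\E[\phi_n\mid e^{iT\phi_n}].
\]

Garban and Sep\'ulveda \cite[Theorem 1.1]{GS} found two constants $0<T^-_{rec}\le T^+_{rec}<\infty$ for the Dirichlet field. Below $T^-_{rec}$, the error $F_T-\phi_n$ has bounded variance and exponentially decaying correlations. Above $T^+_{rec}$, every estimator makes a macroscopic error. Both halves of their proof are perturbative, and an interval of temperatures is left undecided. Our main result removes this interval and decides the critical point as well.

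\begin{theorem}\label{T.dir}
There exists $T_c\in(0,\infty)$ such that the following holds for the GFF $\phi_n$ with Dirichlet boundary conditions.
\begin{enumerate}[(a)]
\item If $T<T_c$, there are $c,C>0$ such that for all $n$ and all $x,y\in\Lambda_n$,
\begin{equation}\label{e.decay}
0\le \E\big[(F_T-\phi_n)(x)\,(F_T-\phi_n)(y)\big]\le Ce^{-cn\|x-y\|}.
\end{equation}
Consequently $n^{-2}\ip{F_T-\phi_n,f}$ has $L^2$ norm $O(\|f\|_\infty/n)$.
\item If $T\ge T_c$, then for every continuous $f\not\equiv0$ on $[-1,1]^2$ there is $\delta>0$ such that
\begin{equation}\label{e.macro}
\liminf_{n\to\infty}\ \inf_F\ \P\big[\,|n^{-2}\ip{F(e^{iT\phi_n})-\phi_n,f}|\ge\delta\,\big]>0 .
\end{equation}
Moreover, there is $c>0$ such that whenever $x_n\in\Lambda_n$ converges to a point of $(-1,1)^2$,
\begin{equation}\label{e.log}
\liminf_{n\to\infty}\ \frac1{\log n}\,\inf_F\ \E\big[(F(e^{iT\phi_n})(x_n)-\phi_n(x_n))^2\big]\ge c .
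\end{equation}
\end{enumerate}
\end{theorem}

Thus $T^-_{rec}=T^+_{rec}$. (In \cite{GS} the two-point bound is written without the factor $C$. Such a factor is needed near $T_c$, where the variance at a point becomes large.) The threshold does not depend on the boundary conditions.

\begin{theorem}\label{T.free}
Let $\phi_n$ have free boundary conditions, let $f\not\equiv0$ be smooth with $\int f=0$, and let $T_c$ be the constant of Theorem \ref{T.dir}. If $T<T_c$, then $n^{-2}\ip{F_T-\phi_n,f}\to0$ in $L^2$. If $T\ge T_c$, then \eqref{e.macro} holds for some $\delta>0$.
\end{theorem}

The transition is discontinuous in the following sense.

\begin{corollary}\label{C.jump}
For Dirichlet boundary conditions and continuous $f\not\equiv0$, put
\[
\mathcal E_f(T):=\liminf_{n\to\infty}n^{-4}\,\E\big[\ip{F_T-\phi_n,f}^2\big].
\]
Then $\mathcal E_f(T)=0$ for $T<T_c$, and $T^2\mathcal E_f(T)\ge T_c^2\,\mathcal E_f(T_c)>0$ for $T\ge T_c$.
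\end{corollary}

We do not determine the value of $T_c$; see Section \ref{S.open}. The only result of \cite{GS} used below is that \eqref{e.macro} holds for large $T$, and it serves only to show $T_c<\infty$.

\subsection{Integer-valued fields with and without disorder}
Given $e^{iT\phi_n}$, the field is a multiple of an integer-valued GFF whose fibres are shifted by a quenched disorder. In the language of spin glasses, the model lies on the Nishimori line \cite{Nis}. It can also be seen as a version of the synchronisation problem of \cite{AMMSS} with group $\Z$.

The main progress on the range of recovery since \cite{GS} is due to Aru and Junnila \cite{AJ}. They reconstructed the continuum GFF from its imaginary chaos. Combined with \cite[Proposition 6.1]{GS}, this gives macroscopic recovery for $T<2\sqrt\pi$, without a rate and without \eqref{e.decay}.

Much more is known without disorder. The rough phase of the integer-valued GFF was established by Fr\"ohlich and Spencer \cite{FS}. Lammers \cite{Lam} proved a dichotomy between exponential decay and logarithmic delocalisation, with the critical point on the delocalised side. Convergence to the GFF throughout the rough phase is the subject of the recent preprint \cite{OAI}, and disorder in the couplings is studied in \cite{DEG}. Theorem \ref{T.dir} is the counterpart of Lammers' dichotomy for the reconstruction problem. His proof rests on an FKG inequality for the absolute value of the field and on the symmetries of the lattice. We know of no such inequality in the presence of shifts, and the symmetries survive only after averaging over the disorder.

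\subsection{Idea of the proof}
As in \cite{GS}, we study the difference $h$ of two fields that are conditionally independent given the observation, and we embed their gradients in white noises. Given the sum of the two fields, the disorder affects $\nabla h$ only through its parity. This allows us to write $\nabla h$ as a sum of dual paths with independent orientations. The passage to sum and difference goes back to Ginibre \cite{Gin} (see \cite{RSD} for lattices). The decomposition into paths is the one that van Engelenburg and Lis \cite{EL} use for the XY model. See also \cite{AHPS} for the link between XY and Gaussian weights, and \cite{She} for cluster swapping.

The order parameter $\kappa$ is the error, per unit area, made in estimating the total slope of the field in a large rectangle with free boundary. It exists by subadditivity. Subadditivity and saturation of such affine variances also appear, without disorder, in \cite{Bha}.

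If $\kappa$ is small, few paths join distant boundary points of a large box. The average error along each side is then close to one common integer. A block version of the annealed Peierls argument of \cite{GS} gives exponential decay (Section \ref{S.loc}).

The main difficulty is to pass from $\kappa>0$, which concerns free boundaries, to a Dirichlet square. Knowing the field exactly along a whole curve is an unbounded amount of information, and it might freeze the interior. We deal with this in two steps (Section \ref{S.deloc}).
\begin{enumerate}
\item A path between two boundary points meets the boundary nowhere else. Reversing it therefore shifts one boundary arc by exactly $1$ and leaves the other unchanged. We deduce that two short boundary segments can be shifted rigidly against each other at bounded cost.
\item If a set can be shifted against $S_1$ and against $S_2$, then it can be shifted against $S_1\cup S_2$. This gluing lemma does the work usually done by Russo--Seymour--Welsh estimates. Finitely many applications produce a shift of the centre of a square against its entire boundary.
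\end{enumerate}

\section{Preliminaries}

From now on we work on $\Z^2$, identify $\Lambda_n$ with a square of side $2n$, and set
\[
t:=T^2/(2\pi)^2 .
\]
Constants $c,C>0$ may depend on $t$ and on the test function $f$, but never on the size of the domain.

\subsection{Discrete differential calculus}
Edges are oriented upwards or to the right. Given a finite set $E$ of edges, a \emph{$1$-form} is an element of $\R^E$, extended by zero, and $\ip{\cdot,\cdot}$ and $\|\cdot\|$ denote the Euclidean product and norm. We write $\nabla m(xy)=m(y)-m(x)$, and $\curl\omega(u)$ for the circulation of $\omega$ around the face $u$. A \emph{rectangle} is a subgraph induced by a product of two intervals. On a rectangle, an integer $1$-form with zero curl on all inner faces is the gradient of an integer function.

Faces are identified with their centres. Let $e_L$ and $e_R$ be the faces to the left and to the right of $e$. For a function $\psi$ on faces, put $\nabla^*\psi(e)=\psi(e_R)-\psi(e_L)$ for $e\in E$. A path $\gamma$ of the dual lattice that crosses only edges of $E$ defines a $1$-form: $\gamma(e)$ is the number of its steps from $e_L$ to $e_R$, minus the number from $e_R$ to $e_L$. Its curl vanishes except at the endpoints, and
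\begin{equation}\label{e.stokes}
\ip{\nabla^*\psi,\gamma}=\psi(\text{end of }\gamma)-\psi(\text{start of }\gamma).
\end{equation}
We write $\be$ and $\be'$ for the indicators of the vertical and of the horizontal edges. Note that $\be=\nabla^*x_1$.

\subsection{White noise modulo a lattice}
A \emph{white noise} $\xi$ has independent $N(0,t)$ coordinates. Let $L$ be a subgroup of $\Z^E$ and let $[\xi]=\xi+L$. Given this class, $\xi$ is distributed on it with weights $e^{-\|\cdot\|^2/2t}$.

\begin{definition}
An \emph{$L$-pair} consists of two white noises $\xi,\xi'$ with the same class, conditionally independent given that class. We write $d=\xi'-\xi$ and
\[
M_L(\omega):=\E\big[\Var(\ip{\omega,\xi}\mid[\xi])\big]=\tfrac12\E\ip{\omega,d}^2 .
\]
\end{definition}

Clearly $M_L(\omega)\le t\|\omega\|^2$. By Cauchy--Schwarz,
\begin{equation}\label{e.subg}
\E e^{\ip{\omega,d}}\le e^{2t\|\omega\|^2}.
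\end{equation}

\begin{lemma}\label{L.mono}
$M_L(\omega)$ is non-decreasing in $L$. As a function of $t$ it is non-decreasing and upper semicontinuous.
\end{lemma}
\begin{proof}
A smaller lattice gives a larger $\sigma$-field. A noise of larger variance can be written $\xi+\eta$ with $\eta$ independent of $\xi$, and revealing $\eta$ brings us back to the problem for $\xi$. Finally, $M_L(\omega)$ is the infimum over bounded measurable $g$ of $\E(\ip{\omega,\xi}-g([\xi]))^2$, which is continuous in $t$.
\end{proof}

We also need the following standard facts. Let $G$ be a finite connected graph, $S$ a non-empty set of vertices and $b\in\Z^S$. Let $\mu_\xi^b$ be the law on integer functions $m$ with $m|_S=b$ given by the weights $w(m)=e^{-\|\xi+\nabla m\|^2/2t}$, and let $Z_\xi(b)$ be the total weight. Convexity of the square gives $w(m\vee m')w(m\wedge m')\ge w(m)w(m')$. The theorems of Ahlswede--Daykin \cite{AD}, Holley \cite{Hol} and FKG \cite{FKG}, applied after truncating the heights, then give the next lemma.

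\begin{lemma}\label{L.fkg}
For every $\xi$:
\begin{enumerate}[(i)]
\item $Z_\xi(b\vee b')Z_\xi(b\wedge b')\ge Z_\xi(b)Z_\xi(b')$;
\item $\mu^b_\xi$ is stochastically increasing in $b$;
\item the heights have non-negative covariances under $\mu^b_\xi$.
\end{enumerate}
\end{lemma}

\subsection{Link with the Gaussian free field}
Let $D$ be a square and let $L_D$ consist of the gradients of integer functions vanishing on $\partial D$. For an $L_D$-pair, write $d=\nabla h$ with $h=0$ on $\partial D$, and put
\[
\K_D(x,y):=\tfrac12\E[h(x)h(y)].
\]
We define $\K^{\rm free}_D$ in the same way, with $\partial D$ replaced by the root.

Decompose $\xi=\nabla X+\zeta$, where $X$ vanishes on $\partial D$ and $\zeta$ is orthogonal to all gradients of such functions. Then $X$ and $\zeta$ are independent, and $\phi=X/\sqrt t$ is a Dirichlet GFF. Knowing $[\xi]$ is the same as knowing $\zeta$ and $X\bmod 1$, and knowing $X\bmod1$ is the same as knowing $e^{iT\phi}$. Hence $\phi$ and $\phi'=\phi+h/\sqrt t$ are conditionally independent copies given $e^{iT\phi}$, and
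\begin{equation}\label{e.link}
\E\big[(F_T-\phi)(x)(F_T-\phi)(y)\big]=t^{-1}\K_D(x,y).
\end{equation}
The same holds for free boundary conditions with $\K_D^{\rm free}$.

Given $\xi$, the function $h$ has law $\mu^0_\xi$ with $S=\partial D$. Lemma \ref{L.fkg}(iii) therefore gives
\begin{equation}\label{e.pos}
\K_D(x,y)\ge0 .
\end{equation}
Every linear functional of $h$ has the form $\ip{\omega,d}$. So if $D_1,\dots,D_j\subset D$ are squares with disjoint interiors, Lemma \ref{L.mono} applied to $\sum_iL_{D_i}\subset L_D$ gives
\begin{equation}\label{e.domain}
\K_D\succeq\K_{D_1}+\dots+\K_{D_j}
\end{equation}
as quadratic forms, all kernels being extended by zero. Likewise $\K_D^{\rm free}\succeq\K_{D_1}$ if the root is not interior to $D_1$.

\subsection{A decomposition into paths}
Let $\mathcal F$ be a set of faces and let
\[
L=\{\omega\in\Z^E:\ \curl\omega=0\text{ on }\mathcal F\}.
\]
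Faces outside $\mathcal F$ are called \emph{open}. A \emph{strand} is a dual path that starts and ends at open faces and visits no open face in between. A \emph{loop} is a closed dual path that visits no open face.

\begin{proposition}\label{P.paths}
An $L$-pair can be constructed together with a $\sigma$-field $\mathcal G$, a finite $\mathcal G$-measurable list of loops and strands $\gamma_i$, and signs $\sigma_i$, in such a way that:
\begin{itemize}
\item $[\xi]$ and $\xi+\xi'$ are $\mathcal G$-measurable;
\item given $\mathcal G$, the $\sigma_i$ are independent and uniform in $\{\pm1\}$;
\item $d=\sum_i\sigma_i\gamma_i$.
\end{itemize}
\end{proposition}
\begin{proof}
Condition on $[\xi]$ and $\xi+\xi'$. The possible values of $d$ form a coset $d_0+2L$, which is the set of $d\in L$ with $d\equiv d_0\pmod 2$. Since $\|\xi\|^2+\|\xi'\|^2=\frac12\|\xi+\xi'\|^2+\frac12\|d\|^2$, their weights are $\prod_eq^{d(e)^2}$ with $q=e^{-1/4t}$. Jacobi's triple product reads
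\[
\sum_{j\in\Z}q^{j^2}z^j=\prod_{i\ge1}(1-q^{2i})\big(1+q^{4i-2}+q^{2i-1}(z+z^{-1})\big).
\]
The right side equals $\sum_{N\ge0}w_N(z+z^{-1})^N$ with $w_N\ge0$. Hence
\[
q^{j^2}=\sum_Nw_N\,\#\{\text{sequences of $N$ signs with sum $j$}\}.
\]
Accordingly, we replace the dual edge of each $e$ by a random number $N_e$ of labelled oriented copies with net flow $d(e)$, each choice having weight $w_{N_e}$. We have $N_e\equiv d(e)\pmod 2$. So, given $(N_e)$, the orientation is uniform among those that are balanced at every face of $\mathcal F$.

At each face of $\mathcal F$, match the incoming copies with the outgoing ones uniformly at random. The number of choices depends only on $(N_e)$. Thus, given $(N_e)$, the orientation and the matchings are jointly uniform. Let $\mathcal G$ be generated by $[\xi]$, $\xi+\xi'$, $(N_e)$ and the unoriented matchings. The matchings cut the multigraph into loops and strands. The compatible orientations are obtained by orienting each of these in either direction, and they are equally likely.
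\end{proof}

Changing the sign $\sigma_i$ will be called \emph{reversing} $\gamma_i$. It replaces $(\xi,\xi')$ by $(\xi+\sigma_i\gamma_i,\xi'-\sigma_i\gamma_i)$. Reversing a $\mathcal G$-measurable family of paths preserves the law of the whole configuration.

Suppose that the numbers $\theta_i$ are $\mathcal G$-measurable and that $|\theta_i|\le|\ip{\omega,\gamma_i}|$ for all $i$. Then $\prod_i\cosh(u\theta_i)\le\prod_i\cosh(u\ip{\omega,\gamma_i})$ for all real $u$, and \eqref{e.subg} gives
\begin{equation}\label{e.tail}
\P\Big[\big|\textstyle\sum_i\sigma_i\theta_i\big|\ge x\Big]\le2\exp\Big(-\dfrac{x^2}{8t\|\omega\|^2}\Big).
\end{equation}

\subsection{The critical point}
For a rectangle $R$, a \emph{free pair} is an $L$-pair where $L$ consists of all integer gradients on $R$. We write $M_R$ for $M_L$. Here $\mathcal F$ is the set of inner faces, so a strand crosses boundary edges of $R$ only in its first and last steps.

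Let $B_1,B_2,\dots$ be vertex-disjoint rectangles in $R$. The class of $\xi$ in $R$ determines its class in each $B_i$. Estimating $\ip{\omega,\xi}$ by the sum of the local conditional expectations gives independent centred errors. Therefore
\begin{equation}\label{e.tile}
M_R(\omega)\le\sum_iM_{B_i}(\omega)+t\sum_{e\text{ in no }B_i}\omega(e)^2,
\end{equation}
and the right side is the mean square error of this estimator.

Put $a(R)=M_R(\be)/|R|$, where $|R|$ is the number of vertices. If $B$ has $k$ rows, tiling by copies of $B$ shows that $\limsup a(R)\le a(B)+t/k$ as both sides of $R$ tend to infinity. So the limit exists. Writing $a_k$ for the value of $a$ on a $k\times k$ box, we obtain
\begin{equation}\label{e.kappa}
\kappa(t):=\lim a(R)=\inf_k\,(a_k+t/k).
\end{equation}
By Lemma \ref{L.mono}, $\kappa$ is non-decreasing and upper semicontinuous, and $\kappa(t)\le t$. We set
\[
\eps_0:=2^{-23},\qquad t_c:=\inf\{t:\kappa(t)\ge\eps_0\},\qquad T_c:=2\pi\sqrt{t_c}.
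\]
Then $t_c>0$, and $\kappa(t)\ge\eps_0$ holds exactly when $t\ge t_c$.

\section{Localisation regime}\label{S.loc}

In this section we prove exponential decay under the assumption $\kappa(t)<\eps_0$.

\subsection{The sides of a box have nearly integer errors}

\begin{lemma}\label{L.sides}
Consider a free pair on a $k\times k$ box. With probability at least $1-2^{13}a_k$, we can write $d=\nabla g$ for an integer function $g$ whose averages over the four sides all lie in $(-\frac18,\frac18)$.
\end{lemma}
\begin{proof}
Let $\Delta_i\in\Z^2$ be the displacement between the endpoints of $\gamma_i$. By \eqref{e.stokes}, the sum over $i$ of the squared first coordinates of $\Delta_i$ has mean $\E\ip{\be,d}^2=2k^2a_k$. The same holds for the second coordinates. So $\E\sum_i\|\Delta_i\|_1^2\le8k^2a_k$.

Write $\gamma_i=\nabla g_i$ with $g_i$ an integer function. If $\gamma_i$ is a loop, or a strand whose endpoints coincide, we can take $g_i=0$ on the boundary. Otherwise its endpoints cut the boundary into two arcs. We take $g_i=0$ on the longer arc, so that $g_i=\pm1$ on the shorter one, which has at most $2\|\Delta_i\|_1$ vertices. Put $g=\sum_i\sigma_ig_i$. Its average over a side has second moment at most $4k^{-2}\,\E\sum_i\|\Delta_i\|_1^2\le32a_k$. Chebyshev's inequality, applied to each of the four sides, gives the claim.
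\end{proof}

\subsection{An isolated vortex is detected}

\begin{lemma}\label{L.vortex}
Assume $\kappa(t)<\eps_0$. Let $\xi,\xi'$ be any coupling of two white noises on $\Z^2$ such that $d=\xi'-\xi$ is integer-valued. Suppose that $\curl d$ vanishes on all faces other than $u$ within $\ell^\infty$-distance $r$ of a face $u$. Then
\[
\P[\curl d(u)\neq0]\le Ce^{-cr}.
\]
\end{lemma}
\begin{proof}
Fix $k\ge2$ with $a_k+t/k<\eps_0$. Partition the vertices into $k\times k$ boxes so that $u$ is an inner face of one box $B_0$. We only consider the boxes $B\ne B_0$ within $j=\lfloor r/k\rfloor-2$ steps of $B_0$, diagonal steps being allowed. On such a box $d$ is a gradient, so $\xi$ and $\xi'$ have the same class there. Given $(\xi,\xi')$, sample $\hat\xi_B$ from the conditional law given this class, independently for different boxes. Both $(\hat\xi_B,\xi|_B)$ and $(\hat\xi_B,\xi'|_B)$ are free pairs.

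Say that $B$ is \emph{good for $\xi$} if the following two conditions hold.
\begin{itemize}
\item On $B$ we have $\xi-\hat\xi_B=\nabla g$ with $g$ as in Lemma \ref{L.sides}.
\item The average of $\xi$ over the $k$ edges leaving $B$ upwards lies in $(-\frac18,\frac18)$, and so does its average over the $k$ edges leaving $B$ to the right.
\end{itemize}
These events are independent for different boxes. Each fails with probability at most $2^{13}a_k+2^7t/k\le2^{-10}$. We define \emph{good for $\xi'$} in the same way, and call $B$ \emph{good} if it is good for both.

On a good box, $d=\nabla h_B$ for an integer function $h_B$ whose side averages lie in $(-\frac14,\frac14)$. Let $B,B'$ be adjacent good boxes. The integer $d(xy)-h_{B'}(y)+h_B(x)$ is the same for all $k$ edges $xy$ from $B$ to $B'$, because the faces between these edges have zero curl. Its average over these edges lies in $(-\frac34,\frac34)$, so it is zero. Hence $d$ is a gradient along any circuit of good boxes. If such a circuit surrounds $B_0$, then $\curl d(u)=0$.

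If there is no such circuit, then there is a self-avoiding $*$-connected path of $j$ boxes, none of them good, starting next to $B_0$. For one of the two noises, at least $j/2$ of these boxes are not good. This has probability at most $8^j\cdot2\cdot2^j\cdot(2^{-10})^{j/2}=2^{1-j}$.
\end{proof}

\subsection{The conditional covariance decays exponentially}

\begin{proposition}\label{P.loc}
If $\kappa(t)<\eps_0$, then $\K_D(x,y)\le Ce^{-c\|x-y\|}$ for every square $D$ and all $x,y\in D$.
\end{proposition}
\begin{proof}
Let $E$ be the set of edges of $D$ not contained in $\partial D$. The other edges play no role, and $L_D$ is the set of integer $1$-forms on $E$ with zero curl on all faces of $D$. We first show that for an $L_D$-pair and two edges $e,e'\in E$ at distance $r$,
\begin{equation}\label{e.grad}
|\E[d(e)d(e')]|\le Ce^{-cr}.
\end{equation}
We may assume that $r$ is large. Choose faces $u$ and $v$ of $D$ adjacent to $e$ and $e'$. Let $\tilde L\supset L_D$ be the lattice obtained by declaring $u$ and $v$ open, and let $(\xi,\tilde\xi)$ be an $\tilde L$-pair with difference $\tilde d$. The total curl of $\tilde d$ is zero, so $\tilde d\in L_D$ if and only if $\curl\tilde d(u)=0$. Extend $\xi$ and $\tilde\xi$ to $\Z^2$ by one and the same independent noise. Lemma \ref{L.vortex} gives
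\[
p:=\P[\tilde d\notin L_D]\le Ce^{-cr}.
\]

Apply Proposition \ref{P.paths} to $\tilde L$, and let $\mathcal C\in\mathcal G$ be the event that some strand joins $u$ and $v$. On $\mathcal C$, the number $\curl\tilde d(u)$ is a non-empty sum of independent signs, so $\P[\mathcal C]\le2p$. A path crossing $e$ has an endpoint at $u$, and a path crossing $e'$ has an endpoint at $v$. Outside $\mathcal C$ no path crosses both edges, and so $\E[\tilde d(e)\tilde d(e')\mid\mathcal G]=0$. The fourth moments of $\tilde d(e)$ and $\tilde d(e')$ are bounded, and Cauchy--Schwarz gives $|\E[\tilde d(e)\tilde d(e')]|\le C\sqrt p$.

Now put $\xi'=\tilde\xi$ if $\tilde d\in L_D$. Otherwise sample $\xi'$ afresh from the conditional law given $\xi+L_D$. Then $(\xi,\xi')$ is an $L_D$-pair, and $d=\tilde d$ with probability $1-p$. Another application of Cauchy--Schwarz proves \eqref{e.grad}.

By symmetry we may assume $y_1-x_1=\|x-y\|_\infty$. Write $h(x)$ as the sum of $d$ over the horizontal edges to the left of $x$, and $-h(y)$ as the sum over those to the right of $y$. The $i$-th edge of the first sum and the $j$-th edge of the second are at distance at least $\|x-y\|_\infty+i+j-2$. Summing \eqref{e.grad} over $i$ and $j$ gives the result, including the case $x=y$.
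\end{proof}

\section{Delocalisation regime}\label{S.deloc}

We now show that $\kappa(t)>0$ forces macroscopic fluctuations in a Dirichlet square.

\subsection{Rigid shifts can be glued}
Let $G$ be a finite connected graph with two disjoint non-empty sets of vertices $A$ and $S$. For $j\in\Z$ and $b\in\Z^S$, let $Z_\xi(j,b)$ be the partition function of Lemma \ref{L.fkg} with boundary values $j$ on $A$ and $b$ on $S$. Put
\[
\rho_\xi(b):=\frac{Z_\xi(1,b)}{Z_\xi(0,b)},\qquad\rho_\xi:=\rho_\xi(0).
\]
By Lemma \ref{L.fkg}(i), $\rho_\xi(b)$ is non-decreasing in $b$. Let $L(A,S)$ be the lattice of gradients of integer functions vanishing on $A\cup S$. Taking classes modulo $L(A,S)$, we see that $\rho$ is the density of the law of $[\xi-\nabla\1_A]$ with respect to the law of $[\xi]$. In particular $\E\rho_\xi=1$.

\begin{definition}
A sequence of triples $(G_\ell,A_\ell,S_\ell)$ is \emph{loose} if $\rho_\xi$ is bounded below in probability, that is, if
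\[
\lim_{\eps\to0}\limsup_{\ell\to\infty}\P[\rho_\xi<\eps]=0.
\]
\end{definition}

Equivalently, the law of $[\xi]$ is contiguous to that of $[\xi-\nabla\1_A]$: events whose probability tends to zero under the second law also do so under the first. We usually drop the index $\ell$. Looseness has the following properties.
\begin{itemize}
\item It is inherited by connected subgraphs and by subsets of $A$ and $S$. Indeed the new class is a function of the old one, and this function maps the two old laws to the two new laws.
\item It is symmetric in $A$ and $S$. Indeed $\nabla\1_S\in-\nabla\1_A+L(A,S)$, and $-\xi$ has the law of $\xi$.
\item It is unaffected by adding new vertices to $A$ and new edges with both ends in $A$, since this does not change $\rho_\xi$.
\end{itemize}

\begin{lemma}[Gluing]\label{L.glue}
If $(G,A,S_1)$ and $(G,A,S_2)$ are loose, then so is $(G,A,S_1\cup S_2)$.
\end{lemma}
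\begin{proof}
We may assume that $S_1$ and $S_2$ are disjoint. Below, $Z$ and $\rho$ refer to $S=S_1\cup S_2$, and $\rho^{(1)}$ refers to $S_1$. The substitutions $m\mapsto-m$, $m\mapsto1-m$ and $m\mapsto m+g$ give
\begin{equation}\label{e.sym}
\begin{gathered}
Z_{-\xi}(-j,-b)=Z_\xi(j,b)=Z_{-\xi}(1-j,1-b),\\
Z_{\xi+\nabla g}(j,b)=Z_\xi(j+g|_A,\,b+g|_S),
\end{gathered}
\end{equation}
for any integer function $g$ that is constant on $A$.

Given $\xi$, for $j=0,1$ sample $m^j$ from the measure of Lemma \ref{L.fkg} with boundary values $j$ on $A$ and $0$ on $S_1$. The function $m^0+1$ has boundary values $1$ on $A\cup S_1$. By Lemma \ref{L.fkg}(ii) we can therefore couple the samples so that $m^1\le m^0+1$. Put $\xi^j=\xi+\nabla m^j$.

The form $\xi^0$ is obtained by resampling $\xi$ within its class modulo $L(A,S_1)$, so it is a white noise. The form $\xi^1$ has the class of $\xi+\nabla\1_A$, and within that class it has Gaussian weights. Its density with respect to the white noise is therefore $\omega\mapsto\rho^{(1)}_{-\omega}$. By assumption, this density is bounded below in probability at $\omega=\xi$. At $\omega=\xi^1$ it equals $1/\rho^{(1)}_\xi$, which is bounded above in probability. Hence the laws of $\xi^1$ and $\xi$ are mutually contiguous.

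Both samples vanish on $S_1$, so $m^1|_S\le m^0|_S+\1_{S_2}$. By \eqref{e.sym} and the monotonicity of $\rho$,
\begin{equation}\label{e.key}
\frac1{\rho_{-\xi^1}}=\rho_\xi(m^1|_S)\le\rho_\xi(m^0|_S+\1_{S_2})=\rho_{\xi^0}(\1_{S_2}).
\end{equation}
We use this inequality twice, with all bounds understood in probability. Since $\E\rho_\xi=1$, the variable $\rho_\xi$ is bounded above, and by contiguity so is $\rho_{-\xi^1}$. By \eqref{e.key}, $\rho_\xi(\1_{S_2})$ is bounded below. Exchanging $S_1$ and $S_2$, we find that $\rho_\xi(\1_{S_1})$ is bounded below too. But \eqref{e.sym} gives
\[
\rho_\xi(\1_{S_2})=1/\rho_{-\xi}(\1_{S_1}),
\]
so $\rho_\xi(\1_{S_2})$ is also bounded above. By \eqref{e.key} again, $\rho_{-\xi^1}$ is bounded below. Contiguity in the other direction shows that $\rho_\xi$ is bounded below.
\end{proof}

\subsection{An affine tilt translates the conditional law}
In this subsection and the next, we translate the lattice so that the faces have integer centres. Let $R=R_\ell$ be the rectangle formed by the vertices in $[0,6\ell]\times[0,\ell]$. We consider a free pair on $R$. A face $p$ is identified with the point $p/\ell$ of $\mathcal R=[0,6]\times[0,1]$, so strands have their endpoints on $\partial\mathcal R$.

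For $\psi\in C^1(\mathcal R)$ put $\omega_\psi=\nabla^*\psi$. Its entries are $O(1/\ell)$, and $\|\omega_\psi\|^2\to\int_{\mathcal R}|\nabla\psi|^2$. The choice $\psi=x_1$ gives $\omega_0:=\be/\ell$, with $\|\omega_0\|^2\le6$. Define
\[
H(\omega):=\log\E\big[e^{\ip{\omega,\xi}}\mid[\xi]\big].
\]

\begin{lemma}\label{L.tilt}
For all $\lambda,s\in\R$ and $\psi\in C^1(\mathcal R)$, as $\ell\to\infty$,
\[
H(\lambda\omega_0+s\omega_\psi)-H(\lambda\omega_0)-H(s\omega_\psi)\longrightarrow\lambda s\,\kappa\int_{\mathcal R}\partial_1\psi\qquad\text{in probability.}
\]
\end{lemma}
\begin{proof}
Let $\Theta(\xi)=\sum_{\nu\in L}e^{-\|\xi+\nu\|^2/2t}$, where $L$ is the lattice of integer gradients on $R$. Completing the square gives
\[
H(\omega)=\tfrac t2\|\omega\|^2+\log\Theta(\xi-t\omega)-\log\Theta(\xi).
\]
The conditional mean of $\ip{\omega_0,\xi}$ is $V(\xi)=-t\,\partial_{\omega_0}\log\Theta(\xi)$. The left side in the statement therefore equals
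\begin{equation}\label{e.mixed}
t\lambda s\ip{\omega_0,\omega_\psi}+\int_0^\lambda\big[V(\xi-tu\omega_0-ts\omega_\psi)-V(\xi-tu\omega_0)\big]\,du .
\end{equation}

Fix $k$ and tile $R$ by $k\times k$ boxes $B$, leaving a margin of width less than $k$. Let $v(\xi|_B)$ be the conditional mean of $\ip{\be,\xi|_B}$ given the class of $\xi$ in $B$, and put $V_k=\ell^{-1}\sum_Bv(\xi|_B)$. This is the estimator used in \eqref{e.tile}. By Pythagoras and \eqref{e.kappa},
\[
\E(V-V_k)^2=\E(\ip{\omega_0,\xi}-V_k)^2-M_R(\omega_0)\xrightarrow[\ell\to\infty]{}6(a_k+t/k-\kappa).
\]
The limit tends to $0$ as $k\to\infty$. For deterministic $\omega$, the Gaussian shift formula and Cauchy--Schwarz give
\[
\E|(V-V_k)(\xi-t\omega)|\le e^{t\|\omega\|^2/2}\,\big(\E(V-V_k)^2\big)^{1/2}.
\]
So we may replace $V$ by $V_k$ in \eqref{e.mixed}. The error tends to $0$ in $L^1$ when first $\ell\to\infty$ and then $k\to\infty$.

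The analogue of $\Theta$ on a box is a Gaussian function of the component of $\xi$ orthogonal to gradients, times a smooth positive periodic function of the gradient component. Hence $v$ has bounded first and second derivatives. Differentiation gives
\[
\partial_\omega v=\ip{\omega,\be}-t^{-1}\Cov\big(\ip{\omega,\xi},\ip{\be,\xi}\mid[\xi]\big),
\]
where all terms refer to the box. In particular $\E\,\partial_\be v=k^2(1-1/k-a_k/t)$, and $\E\,\partial_{\be'}v=0$ by reflection symmetry.

On each box, $\omega_\psi=\ell^{-1}(\partial_1\psi\,\be-\partial_2\psi\,\be')+o(1/\ell)$, uniformly. By Taylor's formula, the bracket in \eqref{e.mixed}, with $V_k$ in place of $V$, equals
\[
-\frac{ts}\ell\sum_B\partial_{\omega_\psi}v(\xi|_B)+O(1/\ell),
\]
uniformly in $u$ between $0$ and $\lambda$. This is a sum of $O(\ell^2)$ independent terms of size $O(\ell^{-2})$. It converges in probability to $-s(t-t/k-a_k)\int\partial_1\psi$. Since $\ip{\omega_0,\omega_\psi}\to\int\partial_1\psi$, the expression \eqref{e.mixed} with $V_k$ converges to $\lambda s(a_k+t/k)\int\partial_1\psi$. It remains to let $k\to\infty$.
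\end{proof}

\subsection{Two short boundary segments are loose}

\begin{proposition}\label{P.segments}
Assume $\kappa=\kappa(t)>0$. There is $\delta>0$ with the following property. Let $\alpha_1,\alpha_2\in[1,5]$. Let $A$ be the set of vertices in the top row of $R$ with abscissa within $\delta\ell$ of $\alpha_1\ell$. Let $S$ be the set of vertices in the bottom row with abscissa within $\delta\ell$ of $\alpha_2\ell$. Then $(R,A,S)$ is loose.
\end{proposition}

\begin{proof}
We tilt the second noise so strongly that some strand must separate $A$ from $S$, and then we reverse that strand. Throughout, $\delta$ is small and $\ell$ is large. In Steps 1--3 the constants $c,C$ depend only on $t$.

\medskip
\noindent\emph{Step 1: three kinds of strands.}
Put $z_1=(\alpha_1,1)$ and $z_2=(\alpha_2,0)$. Removing the discs $B(z_1,2\delta)$ and $B(z_2,2\delta)$ cuts $\partial\mathcal R$ into a left arc $\Gamma_-$ and a right arc $\Gamma_+$. We distinguish three kinds of strands.
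\begin{itemize}
\item A strand is \emph{separating} if it joins $\Gamma_-$ and $\Gamma_+$. We orient it from $\Gamma_-$ to $\Gamma_+$. It is then the gradient of an integer function equal to $1$ on $A$ and to $0$ on $S$, so that
\begin{equation}\label{e.sep}
\gamma_i\in\nabla\1_A+L(A,S).
\end{equation}
\item A strand is \emph{short} if, for $j=1$ or $j=2$, one endpoint lies in $B(z_j,2\delta)$ and the other in $B(z_j,\sqrt\delta)$.
\item A strand is \emph{long} if, for $j=1$ or $j=2$, one endpoint lies in $B(z_j,2\delta)$ and the other outside $B(z_j,\sqrt\delta)$.
\end{itemize}

We choose three functions in $C^1(\mathcal R)$.
\begin{itemize}
\item $\psi$ takes values in $[0,1]$, equals $0$ on $\Gamma_-$ and $1$ on $\Gamma_+$, and satisfies $\int|\nabla\psi|^2\le C\log(1/\delta)$. One may smooth a truncation of $r_-/(r_-+r_+)$, where $r_\pm$ is the distance to $\Gamma_\pm$.
\item $\chi=\chi_1-\chi_2$, where $\chi_j\ge0$ is a logarithmic cutoff equal to $1$ on $B(z_j,2\delta)$ and to $0$ outside $B(z_j,\sqrt\delta)$. Then $\int|\nabla\chi|^2\le C/\log(1/\delta)$.
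\item $\chi'$ differs from $x_1$ by a constant on each $B(z_j,\sqrt\delta)$, and $\int|\nabla\chi'|^2\le C\delta$.
\end{itemize}
Note that $\int\partial_1\psi=1$. Let
\[
U=\ip{\omega_\psi,d}=\sum_i\sigma_i\ip{\omega_\psi,\gamma_i}.
\]
By \eqref{e.stokes}, a separating strand contributes $\sigma_i$ to this sum, and paths of none of the three kinds contribute $0$. Let $U_{\rm short}$ and $U_{\rm long}$ be the contributions of the short and of the long strands. Put also
\[
W=\sum_{i\text{ short}}\sigma_i\ip{\omega_0,\gamma_i}.
\]
For a long strand, $|\ip{\omega_\psi,\gamma_i}|\le1\le|\ip{\omega_\chi,\gamma_i}|$. For a short strand, $\ip{\omega_0,\gamma_i}=\ip{\omega_{\chi'},\gamma_i}$. So \eqref{e.tail} gives, for $x>0$,
\begin{equation}\label{e.tails}
\P[|U_{\rm long}|\ge x]\le2e^{-cx^2\log(1/\delta)},\qquad\P[|W|\ge x]\le2e^{-cx^2/\delta}.
\end{equation}

\medskip
\noindent\emph{Step 2: the tilted measure.}
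For $\lambda>0$ define
\[
\frac{d\Q}{d\P}=\exp\big(\lambda\ip{\omega_0,\xi'}-H(\lambda\omega_0)\big).
\]
Under $\Q$, the form $\xi$ is still a white noise. By Jensen's inequality, $e^{-2H(\lambda\omega_0)}\le\E[e^{-2\lambda\ip{\omega_0,\xi}}\mid[\xi]]$. So the second moment of the density is at most $\E e^{2\lambda\ip{\omega_0,d}}$. By \eqref{e.subg}, every event $\mathcal A$ satisfies
\begin{equation}\label{e.QP}
\Q[\mathcal A]\le e^{24t\lambda^2}\,\P[\mathcal A]^{1/2}.
\end{equation}
Together with \eqref{e.tails}, this shows that if $\delta$ is small enough in terms of $t$ and $\kappa$, then for all $\lambda$,
\begin{equation}\label{e.Qtails}
\Q[|U_{\rm long}|\ge\lambda\kappa/4]+\Q[|W|\ge\delta^{1/4}\lambda]\le4e^{-\lambda^2}.
\end{equation}

By Lemma \ref{L.tilt}, for each $s\in\R$,
\[
\E_\Q\big[e^{s(\ip{\omega_\psi,\xi'}-\lambda\kappa)}\mid[\xi]\big]=e^{H(s\omega_\psi)+o(1)},
\]
where $o(1)$ tends to $0$ in probability. Moreover $\E e^{H(s\omega_\psi)}=e^{ts^2\|\omega_\psi\|^2/2}$. Apply Chernoff's bound conditionally on $[\xi]$, truncate it at $1$, and average. This yields, for $x>0$,
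\[
\limsup_{\ell\to\infty}\Q\big[|\ip{\omega_\psi,\xi'}-\lambda\kappa|\ge x\big]\le2e^{-cx^2/\log(1/\delta)} .
\]
The centred Gaussian variable $\ip{\omega_\psi,\xi}$ obeys the same tail bound. Hence
\begin{equation}\label{e.QU}
\limsup_{\ell\to\infty}\Q[|U-\lambda\kappa|\ge\lambda\kappa/4]\le4e^{-c\lambda^2\kappa^2/\log(1/\delta)}.
\end{equation}

\medskip
\noindent\emph{Step 3: a separating strand exists.}
Let $\mathcal S$ be the event that some separating strand has $\sigma_i=1$. Let $\mathcal B$ be the event that $\mathcal S$ fails and that
\[
|U-\lambda\kappa|<\lambda\kappa/4,\qquad|U_{\rm long}|<\lambda\kappa/4,\qquad|W|<\delta^{1/4}\lambda .
\]
On $\mathcal B$ we have $U_{\rm short}\ge U-U_{\rm long}>\lambda\kappa/2$.

Now reverse all the short strands. This involution preserves $\P$ and $[\xi]$, and it changes $\ip{\omega_0,\xi'}$ by $-W$. On $\mathcal B$ it therefore changes $d\Q/d\P$ by a factor at least $e^{-\delta^{1/4}\lambda^2}$. It also replaces $U$ by $U-2U_{\rm short}$, which is less than $\lambda\kappa/4$ on $\mathcal B$. By \eqref{e.QU},
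\[
\limsup_{\ell\to\infty}\Q[\mathcal B]\le4\exp\Big(\delta^{1/4}\lambda^2-\frac{c\lambda^2\kappa^2}{\log(1/\delta)}\Big).
\]
Fix $\delta$ so small that the exponent is negative. With \eqref{e.Qtails} and \eqref{e.QU}, we obtain
\begin{equation}\label{e.S}
\lim_{\lambda\to\infty}\limsup_{\ell\to\infty}\Q[\mathcal S^c]=0 .
\end{equation}

\medskip
\noindent\emph{Step 4: reversing the strand.}
Let $N$ be the number of separating strands. Then $N\le\E[U^2\mid\mathcal G]$, so $\E N^2\le\E U^4\le C_\delta^2$ for a constant $C_\delta$ independent of $\ell$. Reversing a separating strand with $\sigma_i=1$ replaces $\xi$ by $\xi+\gamma_i$. The function $\rho$ is invariant under $L(A,S)$. So \eqref{e.sep} gives
\begin{align*}
\P[\mathcal S,\ \rho_\xi<\eps]&\le\E\sum_{i\text{ separating}}\1\{\sigma_i=1,\ \rho_\xi<\eps\}\\
&=\E\sum_{i\text{ separating}}\1\{\sigma_i=-1,\ \rho_{\xi-\nabla\1_A}<\eps\}\\
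&\le C_\delta\,\P[\rho_{\xi-\nabla\1_A}<\eps]^{1/2}.
\end{align*}
The last probability equals $\E[\rho_\xi\1\{\rho_\xi<\eps\}]\le\eps$. Since $\xi$ has the same law under $\P$ and $\Q$, \eqref{e.QP} yields
\[
\P[\rho_\xi<\eps]\le\Q[\mathcal S^c]+e^{24t\lambda^2}C_\delta^{1/2}\eps^{1/4}.
\]
Let $\ell\to\infty$, then $\eps\to0$, then $\lambda\to\infty$, and use \eqref{e.S}.
\end{proof}

\subsection{The centre of a Dirichlet square fluctuates}
Let $D_s=\{0,\dots,s\}^2$ and $\ell=\lfloor s/3\rfloor$, and let $A_s=\{\ell,\dots,s-\ell\}^2$.

\begin{proposition}\label{P.deloc}
If $\kappa(t)>0$, then $\ip{\1_{A_s},\K_{D_s}\1_{A_s}}\ge cs^4$ for all large $s$.
\end{proposition}
\begin{proof}
Cover the parts of the top and bottom rows of $R_\ell$ with abscissa in $[\ell,5\ell]$ by a bounded number of segments as in Proposition \ref{P.segments}. Apply Lemma \ref{L.glue} repeatedly, first to the bottom segments and then, by symmetry, to the top ones. After passing to a subgraph, we find that the top and bottom rows of a rectangle with $\ell$ rows and $s+1\le4\ell$ columns form a loose triple with that rectangle.

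Take this rectangle to be the top $\ell$ rows of $D_s$. Add all the lower rows of $D_s$ to its bottom row, and then shrink the resulting set to $A_s$. This shows that $(D_s,A_s,\text{top side})$ is loose. By rotation the same holds for the other three sides. By Lemma \ref{L.glue}, the triple $(D_s,A_s,\partial D_s)$ is loose.

Let $L^*\subset L_{D_s}$ consist of the gradients of integer functions that vanish on $\partial D_s$ and are constant on $A_s$. For an $L^*$-pair, $d=\nabla h$ where, given $\xi$, the value of $h$ on $A_s$ is $j$ with probability proportional to $Z_\xi(j,0)$. This value is non-zero with probability at least $\E[\rho_\xi/(1+\rho_\xi)]\ge c$. Lemma \ref{L.mono} gives $\ip{\1_{A_s},\K_{D_s}\1_{A_s}}\ge c|A_s|^2/2$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{T.dir}]
If $T<T_c$, then $\kappa(t)<\eps_0$. The bound \eqref{e.decay} follows from \eqref{e.link}, \eqref{e.pos} and Proposition \ref{P.loc}, and summing it gives the rest of (a). By \cite[Theorem 1.1(b)]{GS}, the conclusion of (a) fails for large $T$. So $T_c<\infty$.

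Let $T\ge T_c$, so that $\kappa(t)\ge\eps_0$. There is a square on which $f$ has constant sign and $|f|\ge c$. It contains a lattice square $D$ of side $s\ge cn$. By \eqref{e.domain}, \eqref{e.pos} and Proposition \ref{P.deloc},
\begin{equation}\label{e.lower}
\ip{f,\K_{\Lambda_n}f}\ge\ip{f,\K_Df}\ge cn^4 .
\end{equation}
Let $\phi_n,\phi_n'$ be conditionally independent given the observation, and put $Y=n^{-2}\ip{\phi_n'-\phi_n,f}$. Then $\E Y^2\ge c$. Also $\E Y^4\le C$, because $Y$ is a difference of two Gaussian variables of bounded variance. By the Paley--Zygmund inequality, $\P[|Y|\ge2\delta]\ge c$ for some $\delta>0$. On this event any estimator errs by at least $\delta$ for one of the two fields. The two errors have the same law, and \eqref{e.macro} follows.

To prove \eqref{e.log}, put $\bar K(s)=s^{-2}\tr\K_{D_s}$. For large $s$ we have
\[
c_1s^4\le\ip{\1,\K_{D_s}\1}\le C_1s^4 .
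\]
The lower bound comes from Proposition \ref{P.deloc} and \eqref{e.pos}. The upper bound holds because the error is at most the variance of the field. Fix an integer $b\ge2$ with $C_1/b^2\le c_1/2$, and cut $D_{bs}$ into $b^2$ squares of side $s$. By \eqref{e.domain}, $\K_{D_{bs}}$ minus the sum of their kernels is positive semidefinite. Its trace is at least its value on the normalised constant function of the interior vertices. Hence
\[
\tr\K_{D_{bs}}-b^2\tr\K_{D_s}\ge\frac{c_1b^4s^4-C_1b^2s^4}{(bs)^2},
\]
and so $\bar K(bs)\ge\bar K(s)+c_1/2$. Thus $\bar K(b^js_0)\ge c_1j/2$ for some $s_0$ and all $j$.

Let $s=b^js_0$ be the largest such number below the lattice distance from $x_n$ to $\partial\Lambda_n$. Some $y\in D_s$ has $\K_{D_s}(y,y)\ge\bar K(s)$. The translate of $D_s$ that takes $y$ to $x_n$ lies in $\Lambda_n$. So \eqref{e.domain} gives $\K_{\Lambda_n}(x_n,x_n)\ge c_1j/2$, and $j\sim\log n/\log b$.
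\end{proof}

\begin{proof}[Proof of Theorem \ref{T.free}]
Let $f_n$ be $f$ minus its average over $\Lambda_n$. This average is $O(1/n)$. Replacing $f$ by $f_n$ therefore changes $n^{-2}\ip{\phi_n,f}$ by a term of variance $O(n^{-2}\log n)$. In particular $n^{-2}\ip{\phi_n,f}$ has bounded variance.

For $T\ge T_c$, choose the square $D$ in \eqref{e.lower} away from the root. Since $\K_{\Lambda_n}^{\rm free}\succeq\K_D$, the proof of \eqref{e.macro} applies unchanged.

Let $T<T_c$. Proposition \ref{P.loc} gives $\ip{\1_{A_s},\K_{D_s}\1_{A_s}}=O(s^2)$, so Proposition \ref{P.deloc} forces $\kappa(t)=0$. Subtract from $f_n$ its average on each row and sum by parts along the rows. Then sum the row averages by parts along the columns. This gives
\[
n^{-2}\ip{f_n,h}=\ip{\omega_n,\nabla h}\quad\text{for all }h,
\]
where $\omega_n=O(1/n)$, and $\omega_n$ varies by $O(n^{-2})$ between neighbouring parallel edges. Applying \eqref{e.tile} with $k\times k$ boxes, we get
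\[
\limsup_{n\to\infty}M_{\Lambda_n}(\omega_n)\le C(a_k+t/k).
\]
The right side tends to $C\kappa(t)=0$ as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C.jump}]
By \eqref{e.link}, $t\,\mathcal E_f(T)=\liminf_nn^{-4}\ip{f,\K_{\Lambda_n}f}$. This is non-decreasing in $t$ by Lemma \ref{L.mono}. It vanishes for $T<T_c$ by Theorem \ref{T.dir}(a), and it is positive at $T_c$ by \eqref{e.lower}.
\end{proof}

\section{Open questions on $T_c$}\label{S.open}

It was conjectured in \cite{GS} that $T^-_{rec}\ge2\sqrt\pi$ and that $T^+_{rec}\le2\sqrt{2\pi}$. Both are now statements about the one number $T_c$.

The first follows from \cite{AJ} and \cite[Proposition 6.1]{GS}. The latter relies on a convergence of the discrete imaginary chaos whose proof is sketched in \cite{GS}. Granting it, Theorem \ref{T.dir} upgrades macroscopic recovery to the exponential decay \eqref{e.decay} for all $T<2\sqrt\pi$.

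We do not prove the second conjecture. By Theorem \ref{T.dir}, it would be enough to show that \eqref{e.decay} fails at $T=2\sqrt{2\pi}$.

We also do not identify the size of the jump in Corollary \ref{C.jump}. We expect that for $T\ge T_c$ the error $\phi_n-F_T$ converges to a Dirichlet GFF whose covariance is multiplied by $\kappa(t)/t$. The Kosterlitz--Thouless picture suggests the universal value $\kappa(t_c)=1/\pi$. See \cite{TWFPA} for predictions of this kind in a closely related decoding problem.

\end{document}
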